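\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\nas}{\nabla_{\!\mathrm{ang}}}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\I}{\infty}
\newcommand{\loc}{\mathrm{loc}}
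\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split}#1\end{split}\end{equation}}

\title[Nonradial critical wave equation without a priori bounds]{Global dynamics of the nonradial energy-critical wave equation without a priori bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing energy-critical wave equation in every dimension $d\ge3$, with no symmetry assumption. We prove that the energy norm of a solution on a time interval is controlled by its values at the two endpoints. Consequently all global solutions are bounded, at a finite blow-up time the norm either stays bounded or tends to infinity, and in the latter case all nearby solutions blow up. Every global solution splits into radiation and solitons along a sequence of times. Below twice the ground state energy it either scatters or converges to radiation plus one ground state soliton.
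\end{abstract}

\maketitle

\section{Introduction}

We study real-valued solutions of
\EQ{\label{NLW}
 \ddot u-\Delta u=f(u):=|u|^{p-1}u,\qquad p=\frac{d+2}{d-2}=2^*-1,\qquad d\ge3,}
with $\vec u=(u,\dot u)$ in $\HH=\dot H^1(\R^d)\times L^2(\R^d)$. For $O\subset\R^d$ we write $\|\fy\|_{\HH(O)}^2=\int_O|\na\fy_1|^2+|\fy_2|^2$. The energy and momentum
\[
 E(\vec u)=\tfrac12\|\dot u\|_2^2+J(u),\quad J(u)=\tfrac12\|\na u\|_2^2-\tfrac1{2^*}\|u\|_{2^*}^{2^*},\quad P(\vec u)=-\int\dot u\,\na u\,dx
\]
are conserved. Put $\ka=(d-2)/2$. Each nonzero static solution $Q\in\dot H^1$ generates solitons of velocity $|\ell|<1$, scale $\la>0$ and center $c\in\R^d$, whose data are
\[
 \vec Q_{\ell,\la,c}=(Q_{\ell,\la,c},-\ell\cdot\na Q_{\ell,\la,c}),\qquad Q_{\ell,\la,c}(x)=\la^{-\ka}Q\big(A_\ell(x-c)/\la\big),
\]
where $A_\ell=(I-\ell\otimes\ell)^{-1/2}$. The ground state is $W=(1+\frac{|x|^2}{d(d-2)})^{-\ka}$, and we set $\cS_\ell=\{\pm\vec W_{\ell,\la,c}\mid\la>0,\ c\in\R^d\}$.

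The dynamics for $E\le J(W)$ was described by Kenig, Merle \cite{KM} and Duyckaerts, Merle \cite{DM}. Krieger, Nakanishi and Schlag \cite{KNS} treated $d=3,5$ and
\EQ{\label{KNS range}
 E(\vec u)<\sqrt{J(W)^2+\e^4+|P(\vec u)|^2},\qquad 0<\e\ll1.}
They showed that a solution passes at most once through a tube around the ground states, and that after leaving the tube it scatters or blows up in finite time. They later constructed the center-stable manifold \cite{KNS2}.

For larger energies, the radial problem in $d=3$ was settled by Duyckaerts, Kenig and Merle \cite{DKM13}. The other classification results known to us assume that
\EQ{\label{bdd}
 \sup_{0\le t<T_+}\|\vec u(t)\|_\HH<\I,}
where $T_+$ is the maximal time of existence. Under \eqref{bdd}, soliton resolution holds for radial solutions \cite{DKM23,JL}. Without symmetry and for $d\le5$, the radiation was constructed in \cite{DKM19}, and resolution along a sequence of times was proved by Duyckaerts, Jia, Kenig and Merle \cite{DJKM}.

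Very recently, for global solutions obeying \eqref{bdd}, Chen, Holmer and Shen \cite{CHS3} proved for $d=3$ that every sequence of times has a resolving subsequence, and that resolution with fixed profiles holds up to a threshold above $2J(W)$. For $d=5$ they proved that a single nondegenerate soliton persists for all large times \cite{CHS5}. They also showed that resolution with fixed profiles fails in general \cite{CHS5,CHS3c}. Related results of Collot, Duyckaerts, Kenig and Merle for compactly supported data are described in \cite[\S1.1]{CHS3}.

Since the energy is not coercive, \eqref{bdd} is a real hypothesis. To our knowledge it was open, outside the radial three-dimensional case, whether a global solution can be unbounded. It was also open whether the norm can oscillate between bounded and arbitrarily large values before a finite $T_+$. Our first result excludes both.

\begin{thm}\label{thm:bound}
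For each $d\ge3$ there is a nondecreasing function $\Phi:[0,\I)\to[0,\I)$ such that every solution of \eqref{NLW} on an interval $[T_1,T_2]$ satisfies
\[
 \sup_{T_1\le t\le T_2}\|\vec u(t)\|_\HH\le\Phi\big(\max\{\|\vec u(T_1)\|_\HH,\|\vec u(T_2)\|_\HH\}\big).
\]
\end{thm}

This leads to the following classification.

\begin{thm}\label{thm:main}
Let $d\ge3$ and let $u$ be any solution of \eqref{NLW} with $\vec u(0)\in\HH$. Exactly one of the following holds.
\begin{enumerate}
\item[(I)] $T_+<\I$ and $\|\vec u(t)\|_\HH\to\I$ as $t\to T_+$. In this case all data in a neighborhood of $\vec u(0)$ lead to blow-up in finite positive time.
\item[(II)] $T_+<\I$ and \eqref{bdd} holds.
\item[(G)] $T_+=\I$ and $\sup_{t\ge0}\|\vec u(t)\|_\HH\le\Phi(\sqrt d\,\|\vec u(0)\|_\HH+1)$.
\end{enumerate}
In case {\rm(G)} there are a free wave $v$, times $t_n\to\I$, an integer $N\ge0$, nonzero static solutions $Q^j$ and velocities $|\ell_j|<1$ such that
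\EQ{\label{seq}
 \vec u(t_n)=\vec v(t_n)+\sum_{j=1}^N\vec Q^j_{\ell_j,\la_{j,n},c_{j,n}}+o_\HH(1),}
where $\la_{j,n}/t_n\to0$, $c_{j,n}/t_n\to\ell_j$, and
\EQ{\label{orth}
 |\log(\la_{j,n}/\la_{k,n})|+|c_{j,n}-c_{k,n}|/\la_{j,n}\to\I\qquad(j\ne k).}
Suppose in addition that
\EQ{\label{range}
 E(\vec u)<\sqrt{4J(W)^2+|P(\vec u)|^2}.}
Then in case {\rm(G)} either $\|\vec u(t)-\vec v(t)\|_\HH\to0$, or there are a sign, a velocity $|\ell|<1$ and functions $\la(t)=o(t)$, $c(t)=\ell t+o(t)$ such that
\EQ{\label{one}
 \vec u(t)=\vec v(t)\pm\vec W_{\ell,\la(t),c(t)}+o_\HH(1)\qquad(t\to\I).}
\end{thm}

The constant $4$ in \eqref{range} is optimal, at least for $d=5,6$: there are global two-bubble solutions with $E=2J(W)$ and $P=0$ \cite{JM,J}.

To compare with \cite{KNS}, note that \eqref{one} gives $\|\vec v\|_\HH^2\le2(E(\vec u)-J(W))$. If $E(\vec u)<J(W)+\e^2$, such a solution is therefore eventually within $\sqrt2\,\e$ of $\cS_\ell$, and all other solutions scatter or blow up in finite time. So Theorem~\ref{thm:main} extends that alternative from \eqref{KNS range} to \eqref{range} and to all dimensions, and it also describes the global solutions which stay in the tube. Under the extra hypothesis \eqref{bdd}, \eqref{seq} was known for $d\le5$ \cite{DJKM}, and \eqref{one} for $d=3,5$ \cite{CHS3,CHS5}.

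The one-pass theorem also holds in all dimensions, in the following form.

\begin{thm}\label{thm:onepass}
Let $d\ge3$, $|\ell|<1$ and $\de>0$. There is $\eta>0$ such that if a solution on $[T_1,T_2]$ satisfies $\dist_\HH(\vec u(T_i),\cS_\ell)\le\eta$ for $i=1,2$, then $\dist_\HH(\vec u(t),\cS_\ell)\le\de$ on all of $[T_1,T_2]$.
\end{thm}

We record two consequences which need no restriction on the energy.

\begin{cor}\label{cor:closure}
Let $d\ge3$. If $\vec u(0)$ is a limit in $\HH$ of data of forward global solutions, then $\|\vec u(t)\|_\HH\le\Phi(\sqrt d\,\|\vec u(0)\|_\HH+2)$ on $[0,T_+)$. In particular, all solutions starting on the boundary of the set of scattering data satisfy \eqref{bdd}.
\end{cor}

\begin{cor}
Let $d=3$ and $T_+=\I$. Then every sequence $t_n\to\I$ has a subsequence along which a decomposition \eqref{seq} holds.
\end{cor}

The latter is \cite[Theorem 2.4]{CHS3} with its hypothesis \eqref{bdd} removed by Theorem~\ref{thm:main}. One would like the same statement for $d\ge4$ beyond \eqref{range}, and we do not prove it. Nor do we describe case (II), for which see \cite{DJKM} when $d\le5$. The global existence and uniform Strichartz bound on the scattering side of the tube, and the four open sets of \cite{KNS}, are not extended here to new dimensions.

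The proof of Theorem~\ref{thm:bound} starts from the null energy condition of relativity: the flux of the null component of the energy-momentum through a null hyperplane is a square, whatever the sign of the potential. Averaging over hyperplanes gives a Morrey bound and a Morawetz estimate \emph{outside} the light cone. Together they bound the number of scales at which $u(t)$ is large around any one point. A counting argument then bounds $\|u(t)\|_{2^*}$.

Section~\ref{s:blowup} adds Levine's convexity argument \cite{L}, used in this way in \cite{KM,DKM13,KNS}. Sections~\ref{s:rad} and \ref{s:seq} follow the plan of \cite{DKM19,DJKM}. We take from \cite{KM,DJKM} the self-similar monotonicity formula, and from \cite{JK,DJKM} the selection of times and the removal of the remainder by a virial identity. The ball model for self-similar solutions also appears in \cite{CHS3}. We treat the vicinity of the light cone differently, by defect measures and the conformal energy, and this works in all dimensions. Section~\ref{s:onepass} uses the virial identity on a cone as in \cite{DM,KNS}, but needs neither modulation equations nor an ejection lemma.

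\section{The basic setup}

\subsection{The Cauchy problem}
Let $q=\frac{2(d+1)}{d-2}$, $q_1=\frac{2(d+1)}{d-1}$, and
\[
 S(I)=L^q(I\times\R^d),\qquad X(I)=S(I)\cap L^{q_1}(I;\dot B^{1/2}_{q_1,2}).
\]
Solutions are understood in $C(I;\HH)\cap X_\loc(I)$. Free waves $w$ obey $\|w\|_{X(\R)}\lec\|\vec w\|_\HH$. We use the following standard facts; see \cite{GSV,KM}, and \cite{BCLPZ} for high dimensions.
\begin{enumerate}
\item[(C1)] The equation is locally well posed in $\HH$, with continuous dependence on compact subintervals of existence and finite speed of propagation. A solution in $S([t_0,\I))$ scatters.
\item[(C2)] Given $M,\e>0$ there is $\eta>0$ with the following property. If a free wave $w$ has $\|\vec w\|_\HH\le M$ and $\|w\|_{S(I)}\le\eta$, then the solution $u$ with the same data at $t_0\in I$ exists on $I$, and $\|u\|_{S(I)}+\sup_I\|\vec u-\vec w\|_\HH\le\e$.
\item[(C3)] If $\|w\|_{X(I)}$ is smaller than a constant depending only on $d$, then this solution exists on $I$, and $\|u\|_{X(I)}+\sup_I\|\vec u-\vec w\|_\HH\lec\|w\|_{X(I)}$.
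\end{enumerate}

\begin{lem}\label{lem:local}
Let $u$ be a solution on $I\ni t_0$ and $v$ a free wave. Suppose that $\vec u(t_0)-\vec v(t_0)$ agrees with $\psi\in\HH$ on an open set $O$, and that $\e:=\|\psi\|_\HH+\|v\|_{X(I)}\le\e_0(d)$. Put $O_t=\{x\mid\dist(x,O^c)>|t-t_0|\}$. Then for $t\in I$
\[
 \|\vec u-\vec v\|_{\HH(O_t)}+\|u-v\|_{L^{2^*}(O_t)}+\|(u-v)/|x|\|_{L^2(O_t)}\lec\e,
\]
and $\|u\|_{L^q(\{t\in I,\,x\in O_t\})}\lec\e$.
\end{lem}
\begin{proof}
On $O_t$, $u$ equals the solution with data $\vec v(t_0)+\psi$. Apply (C3) and the inequalities of Sobolev and Hardy.
\end{proof}

If $O$ is the exterior of a ball, harmonic extension of the first component provides $\psi$ with $\|\psi\|_\HH\lec\|\vec u(t_0)-\vec v(t_0)\|_{\HH(O)}$. In particular, with $\p=\na_{t,x}$,
\EQ{\label{ext}
 \lim_{R\to\I}\ \sup_{0\le t<T_+}\int_{|x|>t+R}\Big[|\p u|^2+|u|^{2^*}+\frac{u^2}{|x|^2}\Big]dx=0.}

\subsection{Conservation laws}
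Write $z=(t,x)$ and $r=|x|$. Indices are raised with $g=\mathrm{diag}(-1,1,\dots,1)$, and $\Box=\p^\al\p_\al$. The energy-momentum tensor is
\[
 \TT_{\al\be}[u]=\p_\al u\,\p_\be u-g_{\al\be}\big(\tfrac12\p^\ga u\,\p_\ga u-\tfrac1{2^*}|u|^{2^*}\big),
\]
and $\TT^{\mathrm{lin}}$ is the same expression without the potential term. Solutions satisfy, in the sense of distributions,
\EQ{\label{cons}
 \p^\al\TT_{\al\be}=0,\qquad\tfrac12\Box(u^2)=\p^\al u\,\p_\al u-|u|^{2^*}.}
We shall often use $\frac12-\frac1{2^*}=\frac1d$. We denote by $Z$ any of the Lorentz fields $z_\al\p_\be-z_\be\p_\al$, by $\Gamma=t\p_t+x\cdot\na$ the scaling field, and by $\nas$ the angular part of $\na$. Finally $L=\p_t+\p_r$ and $s=t-r$.

\subsection{Free waves}
Let $\cK(w;t)=\|w(t)\|_2^2+\|\Gamma w(t)\|_2^2+\sum_Z\|Zw(t)\|_2^2$. For a free wave with compactly supported data and $d\ge3$, the conformal energy estimate \cite[\S6.3]{H} gives, for $t,t_0\ge0$,
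\EQ{\label{conf}
 \|s\,\p w(t)\|_2^2+\|(t+r)\nas w(t)\|_2^2+\|w(t)\|_2^2\lec\cK(w;t)\lec\cK(w;t_0).}
By density, the energy of any free wave in $\{s>A\}$ tends to $0$ as $A\to\I$, uniformly in $t\ge0$. Also $\|w(t)\|_{2^*}\to0$ as $t\to\I$. Interpolation of Strichartz estimates gives, for some $\theta>0$,
\EQ{\label{interp}
 \|w\|_{S(I)}\lec\|w\|_{L^\I(I;L^{2^*})}^\theta\|\vec w\|_\HH^{1-\theta}.}

\subsection{Static solutions and profiles}\label{ss:static}
With $\ga=(1-|\ell|^2)^{-1/2}$ one has
\EQ{\label{EP}
 E(\vec Q_{\ell,\la,c})=\ga J(Q),\qquad P(\vec Q_{\ell,\la,c})=\ga\ell J(Q).}
A nonzero static solution of one sign is $\pm W$ up to scaling and translation \cite{CGS}. One that changes sign has $J(Q)\ge2J(W)$, as one sees by testing the equation with $Q_\pm$ and using the sharp Sobolev inequality.

By \cite{G}, a bounded sequence $\fy_n$ in $\dot H^1$ has a subsequence such that
\[
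 \fy_n=\sum_{j\le N}\la_{j,n}^{-\ka}\fy^j\Big(\frac{\cdot-c_{j,n}}{\la_{j,n}}\Big)+r_n^N,\qquad\lim_{N\to\I}\limsup_{n\to\I}\|r_n^N\|_{2^*}=0.
\]
Here \eqref{orth} holds, the profile $\fy^j$ is the weak limit of $\la_{j,n}^\ka\fy_n(c_{j,n}+\la_{j,n}\cdot)$, and $\sum_j\|\na\fy^j\|_2^2<\I$.

\section{Null flux, counting of scales, the a priori bound}

In this section $u$ is a solution on $[T_1,T_2]$ with $\|\vec u(T_i)\|_\HH\le M$ for $i=1,2$. The constants $C_M$ depend only on $d$ and $M$. Let $\Sigma_R=\{|t|<R,\ r<R\}$ and $\Omega=\{|t|<r\}$. The estimates below are invariant under scaling, and by translation any point may serve as the origin.

\begin{lem}\label{lem:flux}
If $[-2R,2R]\subset[T_1,T_2]$, then
\EQ{\label{Morrey}
 \iint_{\Sigma_R}\big[|\p u|^2+|u|^{2^*}\big]dx\,dt\le C_MR.}
Moreover,
\EQ{\label{Morawetz}
 \iint_{\Omega\cap\{T_1<t<T_2\}}\Big(1-\frac{t^2}{r^2}\Big)^{\frac{d-1}2}\sum_Z\frac{|Zu|^2}{r^3}\,dx\,dt\le C_M.}
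\end{lem}
\begin{proof}
Let $|\om|=1$, $0\le\phi\in C_c(\R)$ and $\Psi(y)=\int_{-\I}^y\phi$. The vector $(1,\om)$ is null, so the terms containing $g_{\al\be}$ cancel when $\TT$ is contracted with it twice. Thus \eqref{cons} gives
\[
 \frac d{dt}\int\Psi(t-x\cdot\om)\big[\TT_{00}+\dot u\,\om\cdot\na u\big]dx=\int\phi(t-x\cdot\om)(\dot u+\om\cdot\na u)^2dx.
\]
Integrating in time,
\EQ{\label{flux}
 \int_{T_1}^{T_2}\!\!\int\phi(t-x\cdot\om)(\dot u+\om\cdot\na u)^2\,dx\,dt\le C_M\int\phi.}
Take $\phi=1$ on $[-4R,4R]$ and sum over $\om=\pm e_j$. This gives $\iint_{\Sigma_{2R}}|\p u|^2\le C_MR$.

For the potential term, scale to $R=1$. Test the second identity in \eqref{cons} with $\chi^d$, where $\chi\in C_c^\I(\Sigma_2)$, $0\le\chi\le1$, and $\chi=1$ on $\Sigma_1$. Then
\[
 \iint\chi^d|u|^{2^*}\le C_M+C\iint_{\Sigma_2}\chi^{d-2}u^2=C_M+C\iint_{\Sigma_2}(\chi^d|u|^{2^*})^{2/2^*},
\]
and Young's inequality yields \eqref{Morrey}.

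Next, integrate \eqref{flux} over $\om\in S^{d-1}$ and let $\phi$ run through an approximate identity. At a point of $\Omega$, the integral over $\om$ converges to
\[
 \frac{|S^{d-2}|}r\Big(1-\frac{t^2}{r^2}\Big)^{\frac{d-3}2}\Big[\Big(\dot u+\frac tr\p_ru\Big)^2+\Big(1-\frac{t^2}{r^2}\Big)\frac{|\nas u|^2}{d-1}\Big].
\]
Since $|Zu|\lec|r\dot u+t\p_ru|+r|\nas u|$ on $\Omega$, Fatou's lemma gives \eqref{Morawetz}.
\end{proof}

Estimate \eqref{Morawetz} misses the derivative in the direction $\Gamma$. The next lemma recovers it.

\begin{lem}\label{lem:rigid}
Let $u_n$ be solutions on $[-\tau_n,\tau_n]$, with $\tau_n\to\I$, which satisfy \eqref{Morrey} for $R\le\tau_n/2$ with a fixed constant. If $Zu_n\to0$ in $L^2_\loc(\Omega)$ for all $Z$, then $\|u_n(0)\|_{L^{2^*}(1\le r\le2)}\to0$.
\end{lem}
\begin{proof}
We first observe that a positive Radon measure $m$ on $\Omega$ vanishes if it is invariant under the connected Lorentz group and $m(\Omega\cap\Sigma_R)\lec R$. Indeed, write $z=\varrho(\sinh y,\theta\cosh y)$ with $|\theta|=1$. The group is transitive on each hyperboloid $\varrho=\mathrm{const}$, so $m=m_0(d\varrho)\cosh^{d-1}y\,dy\,d\theta$. If $m_0\ne0$, then $m(\Omega\cap\Sigma_R)\gec R^{d-1}$ for large $R$, which is impossible since $d\ge3$.

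Along a subsequence, $u_n\to U$ in $L^2_\loc$ and weakly in $H^1_\loc$. We have $ZU=0$ on $\Omega$, so the observation applies to $|U|^{2^*}dz$. Hence $U=0$ on $\Omega$.

Let $\sigma=r^2-t^2$. The identity $\sigma\p_\al=z_\al\Gamma+z^\be(z_\be\p_\al-z_\al\p_\be)$ shows that $\p_\al u_n-z_\al\sigma^{-1}\Gamma u_n\to0$ in $L^2_\loc(\Omega)$. Let the measure $\nu$ be a weak limit of $\sigma^{-1}(\Gamma u_n)^2$ on $\Omega$. Then $\p_\al u_n\p_\be u_n\rightharpoonup\sigma^{-1}z_\al z_\be\,\nu$. As $U=0$, the second identity in \eqref{cons} gives $|u_n|^{2^*}\rightharpoonup\nu$. The first identity therefore becomes
\[
 \p^\al\big[(\sigma^{-1}z_\al z_\be-d^{-1}g_{\al\be})\nu\big]=0.
\]
It says that $\p_\be\nu$ is $z_\be$ times a distribution. Thus $Z\nu=0$ for all $Z$, and $\nu$ is invariant. By \eqref{Morrey} and the observation, $\nu=0$.

We conclude that $u_n\to0$ in $H^1_\loc(\Omega)$. Choose $t_n\in[0,\frac18]$ such that $\vec u_n(t_n)\to0$ in $(H^1\times L^2)(\frac12<r<3)$. Now cut off, and apply Lemma~\ref{lem:local} with $v=0$ and $O=\{\frac34<r<\frac52\}$.
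\end{proof}

Let $A_k(x_0)=\{2^k\le|x-x_0|\le2^{k+1}\}$ for $k\in\mathbb Z$.

\begin{prop}\label{prop:count}
For each $\e>0$ there is $N(\e)$, depending only on $\e,d,M$, such that for all $t_0\in[T_1,T_2]$ and $x_0\in\R^d$
\EQ{\label{count}
 \#\{k\mid\|u(t_0)\|_{L^{2^*}(A_k(x_0))}\ge\e\}\le N(\e).}
\end{prop}
\begin{proof}
Let $(t_0,x_0)$ be the origin, and call the indices in \eqref{count} bad. Let $T_i$ be the endpoint nearer to $0$, and $\tau=|T_i|$. Put
\[
 m_k^2=\int_{2^{k-1}<r<3\cdot2^k}\big[|\p u|^2+r^{-2}u^2\big](T_i,x)\,dx.
\]
By Hardy's inequality $\sum m_k^2\lec M^2$. If $2^k\ge8\tau$ and $m_k$ is small, then Lemma~\ref{lem:local} gives $\|u(0)\|_{L^{2^*}(A_k)}\lec m_k$. So the number of bad $k$ with $2^k\ge8\tau$ is bounded as claimed.

Suppose that there are solutions $u_n$, with the same $M$, having at least $n$ bad indices with $2^k<8\tau_n$. Let $l_n=\lfloor\sqrt n\rfloor$. At least $n-l_n-3$ of these indices satisfy $2^{k+l_n}\le\tau_n$. The corresponding regions $\Omega\cap\{2^{k-l_n}<r<2^{k+l_n}\}$ lie in $\{|t|<\tau_n\}$ and overlap at most $2l_n+1$ times. Hence on one of them the integral in \eqref{Morawetz} is $O(C_Mn^{-1/2})$. Rescale so that this index becomes $k=0$. The resulting sequence contradicts Lemma~\ref{lem:rigid}.
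\end{proof}

It remains to pass from one center to all of space. This step does not involve the equation.

\begin{lem}\label{lem:static}
Suppose that $\fy\in\dot H^1$ satisfies \eqref{count}, in place of $u(t_0)$, for all $\e$ and $x_0$. Then for $0<\theta<\frac12$
\[
 \|\fy\|_{2^*}^{2^*}\le C_1+C_d\,\theta^{2/d}\|\na\fy\|_2^2,
\]
where $C_1$ depends only on $d$, $\theta$ and the function $N(\cdot)$.
\end{lem}
\begin{proof}
Let $h_k=2^{-k\ka}$. A dyadic cube $Q$ of side $2^k$ has $h_k^{2^*}|Q|=1$. Put $y_Q=h_k^{2^*}|Q\cap\{|\fy|>h_{k-1}\}|\le1$, so that $\|\fy\|_{2^*}^{2^*}\lec\sum_Qy_Q$. Call $Q$ \emph{heavy} if
\[
 |Q\cap\{|\fy|>h_k\}|\ge\theta|Q|.
\]
The truncations $\fy_k=\min\{(|\fy|-h_k)_+,h_{k-1}-h_k\}$ satisfy $\sum_k\|\na\fy_k\|_2^2\le\|\na\fy\|_2^2$. If $Q$ is not heavy, then $y_Q\le\theta$ and $\fy_k$ vanishes on half of $Q$. The Sobolev--Poincar\'e inequality gives $y_Q^{2/2^*}\lec\|\na\fy_k\|_{L^2(Q)}^2$, whence $y_Q\lec\theta^{2/d}\|\na\fy_k\|_{L^2(Q)}^2$. So it suffices to bound the number of heavy cubes.

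Fix $x_0$ and let $\varrho(Q)=\sup_{x\in Q}|x-x_0|$. There is $c=c(\theta,d)\in(0,\frac12)$ such that every heavy cube satisfies
\[
 \int_{c\varrho(Q)\le|x-x_0|\le\varrho(Q)}|\fy|^{2^*}dx\ge\theta/2.
\]
Indeed, if $\varrho(Q)\ge2\diam Q$, then $Q$ lies in this region. Otherwise the ball $B(x_0,c\varrho(Q))$ has measure at most $\theta|Q|/2$ for small $c$. By \eqref{count}, it follows that the integers $\lfloor\log_2\varrho(Q)\rfloor$, with $Q$ heavy, take at most $K$ values. Here $K$ depends only on $d,\theta,N(\cdot)$.

Let $n(K)$ be the supremum of the cardinalities of finite families $\cF$ of dyadic cubes for which these integers take at most $K$ values, for every $x_0\in\bigcup\cF$. Then $n(0)=0$. Given such a family, let $D=\diam\bigcup\cF$. At most $C_d$ of its cubes have diameter $\ge D/100$. The others can be divided into $C_d$ groups, each with a union of diameter $\le D/25$. For $x_0$ in such a union, all cubes of the group have $\varrho\le D/25$, while some cube of $\cF$ has $\varrho\ge D/2$. So the group takes at most $K-1$ values. Hence $n(K)\le C_d+C_d\,n(K-1)$, and $n(K)$ is finite.
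\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
We have $2E(\vec u)\le M^2$. By Proposition~\ref{prop:count} and Lemma~\ref{lem:static},
\[
 \|\vec u(t)\|_\HH^2=2E(\vec u)+\tfrac2{2^*}\|u(t)\|_{2^*}^{2^*}\le M^2+C(d,\theta,M)+C_d\,\theta^{2/d}\|\vec u(t)\|_\HH^2.
\]
Fix $\theta$ with $C_d\theta^{2/d}\le\frac12$.
\end{proof}

\section{Blow-up after growth of the norm}\label{s:blowup}

The following lemma is known for $d=3$ \cite{DKM13}. We include the proof.

\begin{lem}\label{lem:liminf}
If $T_+=\I$, then $\liminf_{t\to\I}\|\vec u(t)\|_\HH^2\le d\,E(\vec u)$.
\end{lem}
\begin{proof}
Suppose not. Then there is $c>0$ such that for large $t$
\[
 \|\dot u\|_2^2-\|\na u\|_2^2+\|u\|_{2^*}^{2^*}=2\|\dot u\|_2^2+\tfrac2{d-2}\big(\|\vec u\|_\HH^2-dE\big)\ge(2+c)\|\dot u\|_2^2+2c.
\]
Let $\e>0$ be small in terms of $c$, and choose $R$ so that the supremum in \eqref{ext} is at most $\e$. Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\I)$. Put
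\[
 \chi=\chi_0\big(r/(t+R)\big),\qquad y=\int\chi u^2\,dx,\qquad b=\int\chi u\dot u\,dx.
\]
By \eqref{cons}, $b'\ge(2+c)\|\dot u\|_2^2+c$ for large $t$. Hence $b\ge ct/2$ eventually. Moreover $0\le y'-2b=\int\dot\chi u^2\lec\e(t+R)$, so that $2b\le y'\le(2+\frac c2)b$ for large $t$. Since $b^2\le y\|\dot u\|_2^2$, we obtain $b'/b\ge(1+c')y'/y$ with $c'>0$. Thus $y'\gec y^{1+c'}$, and $y$ cannot stay finite.
\end{proof}

\begin{proof}[Proof of the trichotomy in Theorem~\ref{thm:main} and of Corollary~\ref{cor:closure}]
If $\|\vec u(t)\|_\HH$ is bounded along one sequence $t_n\to T_+$, then Theorem~\ref{thm:bound} on $[0,t_n]$ gives \eqref{bdd}. If $T_+=\I$, then Lemma~\ref{lem:liminf} and $2E\le\|\vec u(0)\|_\HH^2$ provide such a sequence with $\|\vec u(t_n)\|_\HH\le\sqrt d\,\|\vec u(0)\|_\HH+1$. This is the bound in (G). By continuous dependence the bound passes to limits of data, which proves Corollary~\ref{cor:closure}. In particular, data in case (I) are not limits of data of global solutions.
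\end{proof}

\section{The radiation}\label{s:rad}

In this section and the next, $u$ is a forward global solution. We now know that $\|\vec u(t)\|_\HH\le M$ for some $M$, and constants may depend on $M$.

Given $T_n\to\I$, put $u_n(z)=T_n^\ka u(T_nz)$. Along a subsequence, on $\{t>0\}$, we have $u_n\to U$ in $L^2_\loc$ and weakly in $H^1_\loc$, and
\[
 \p_\al u_n\,\p_\be u_n\rightharpoonup\mu_{\al\be},\qquad|u_n|^{2^*}\rightharpoonup\nu
\]
as measures. The matrix $\mu$ is positive semidefinite. By \eqref{ext}, all these limits are supported in $\cC=\{r\le t\}$. From \eqref{cons} we get
\EQ{\label{limcons}
 \p^\al\big[\mu_{\al\be}-g_{\al\be}(\tfrac12\mu^\ga_\ga-\tfrac1{2^*}\nu)\big]=0,\qquad\tfrac12\Box(U^2)=\mu^\ga_\ga-\nu.}
The limit $U\in H^1_\loc\cap L^{2^*}_\loc$ is a weak solution of \eqref{NLW}, so it satisfies the second identity in \eqref{cons}. Hence $\mu^\ga_\ga-\nu$ is absolutely continuous.

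\begin{lem}\label{lem:cone}
The limit measure of $(Lu_n)^2+|\nas u_n|^2$ gives no mass to the cone $\{s=0,\ t>0\}$.
\end{lem}
\begin{proof}
Let $\mu',\nu'$ be the restrictions of $\mu,\nu$ to the cone. Then $\mu'$ has trace $\nu'$. Test the first identity in \eqref{limcons} with $\de\,\zeta(s/\de)Y^\be$, where $Y$ is any test vector field, $\zeta\in C_c^\I(\R)$ and $\zeta'(0)=1$. Since $\p^\al s=-L^\al$, the limit $\de\to0$ gives
\[
 \mu'_{\al\be}L^\al=d^{-1}\nu'L_\be.
\]
Contraction with $L^\be$ yields $\mu'(L,L)=0$. By positivity $\mu'_{\al\be}L^\al=0$, and so $\nu'=0$. The trace of $\mu'$ is its angular part minus $\mu'(L,\p_t-\p_r)=0$. So the angular part vanishes too.
\end{proof}

\begin{prop}\label{prop:rad}
There is a free wave $v$ such that $a:=u-v$ satisfies
\EQ{\label{layer}
 \lim_{\de\to0}\ \limsup_{t\to\I}\|\vec a(t)\|_{\HH(r>(1-\de)t)}=0.}
\end{prop}
\begin{proof}
Take any $T_n\to\I$ and a subsequence as above.

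\emph{Step 1: isolating the wave front.} For small $\de>0$ let
\[
 m(\de)=\de+\sum_\al\mu_{\al\al}(\{1\le t\le2,\ 0<s\le\de\}),
\]
so that $m(\de)\to0$ as $\de\to0$. Fix $\zeta\in C_c^\I(-2,2)$ with $\zeta=1$ on $[-1,1]$. For $\de'<\de/4$ put $y_n=\zeta(s/\de')u_n$. Since $U=0$ for $s<0$, Poincar\'e's inequality in $r$ gives
\[
 \de'^{-2}\iint_{1<t<2,\ |s|<2\de'}U^2\lec\iint_{1<t<2,\ 0<s<2\de'}|\na U|^2\le m(\de).
\]
Together with \eqref{ext}, this shows
\[
 \limsup_{n\to\I}\int_1^2\|\vec u_n-\vec y_n\|_{\HH(s<\de)}^2\,dt\lec m(\de).
\]
Because $Ls=0$, on the support of $y_n$ we have
\[
 |y_n|+|\Gamma y_n|+|Zy_n|\lec|Lu_n|+|\nas u_n|+\de'|\p u_n|+|u_n|.
\]
By Lemma~\ref{lem:cone}, $\limsup_n\int_1^2\cK(y_n;t)\,dt\to0$ as $\de'\to0$.

Keep $\de$ fixed and let $\de'\to0$ slowly with $n$. By Chebyshev's inequality there are $t_n\in[1,2]$ such that the free waves $w_n$ with data $\vec y_n(t_n)$ at time $t_n$ satisfy
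\EQ{\label{front}
 \|\vec u_n(t_n)-\vec w_n(t_n)\|_{\HH(s<\de)}^2\lec m(\de),\qquad\cK(w_n;t_n)\to0.}
For small $\de$ and large $n$ they obey $\|\vec w_n\|_\HH\le M+1$.

\emph{Step 2: the front disperses.} We claim that $\sup_{t\ge t_n}\|w_n(t)\|_{2^*}\to0$. Otherwise $w_n$, evaluated at suitable times $\ge1$, has a nonzero profile $\fy$ with parameters $\la_n,c_n$. By \eqref{conf}, at these times
\[
 \|w_n\|_2+\|\na w_n\|_{L^2(r<1/2)}+\|\nas w_n\|_2\to0.
\]
The first term forces $\la_n\to0$, and the second forces $|c_n|\ge\frac14$ for large $n$. The third then shows that $\fy$ is constant in the directions orthogonal to $\lim c_n/|c_n|$. So $\fy=0$, a contradiction. By \eqref{interp}, $\|w_n\|_{S([t_n,\I))}\to0$.

Extend $(\vec u_n-\vec w_n)(t_n)$ from $\{s<\de\}$ to $\psi_n\in\HH$ with $\|\psi_n\|_\HH^2\lec m(\de)$. Let $\tilde u_n$ be the solution with data $\vec w_n(t_n)+\psi_n$. By (C2), for small $\de$ and large $n$ it is forward global, scatters, and stays within $\epsilon(\de)$ of $w_n$ in $\HH$, where $\epsilon(\de)\to0$ as $\de\to0$. By finite speed of propagation,
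\EQ{\label{agree}
 u_n=\tilde u_n\quad\text{on }\{t\ge t_n,\ s<\de\}.}

\emph{Step 3: the free wave $v$.} For a free wave $w$ put $|w|_A=\lim_{t\to\I}\|\vec w(t)\|_{\HH(s<A)}$. The limit exists by monotonicity. It is a continuous seminorm, and it increases to $\|\vec w\|_\HH$ as $A\to\I$.

Undoing the scaling in \eqref{agree}, we find a bounded sequence of free waves $v^n$ with $\|\vec u(t)-\vec v^n(t)\|_{\HH(s<\de T_n)}\to0$ as $t\to\I$. For fixed $n$ we have $|v^k-v^n|_{\de T_n}=0$ for all large $k$. The kernel of a continuous seminorm is weakly closed. So a weak limit $v$ of $v^k$ satisfies
\[
 \lim_{t\to\I}\|\vec u(t)-\vec v(t)\|_{\HH(s<A)}=0\qquad\text{for all }A.
\]
This property determines $v$. In particular $v$ depends neither on $\de$ nor on $T_n$.

\emph{Step 4.} Let $v_n(z)=T_n^\ka v(T_nz)$. By \eqref{agree}, $|v_n-w_n|_\de\le\epsilon(\de)$. The energies of $v_n$ and $w_n$ in $\{s>\de\}$ tend to $0$ as $n\to\I$, uniformly in $t\ge2$; for $w_n$ this follows from \eqref{conf} and \eqref{front}. Hence $\|\vec v_n-\vec w_n\|_\HH\le\epsilon(\de)+o(1)$. Using \eqref{agree} at $t=2$, we obtain
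\[
 \limsup_{n\to\I}\|\vec a(2T_n)\|_{\HH(s<\de T_n)}\le2\epsilon(\de).
\]
Every sequence $T_n\to\I$ has a subsequence for which this holds for all small $\de$. This proves \eqref{layer}.
\end{proof}

We note three consequences. First, the energy of $v$ in $\{r<(1-\de)t\}$ tends to $0$ for each $\de>0$. So as $t\to\I$,
\EQ{\label{decouple}
 \|v\|_{X([t,\I))}+\|v(t)\|_{2^*}+\int|\p a||\p v|\,dx\to0.}
Second, the tensor $\Theta:=\TT[u]-\TT^{\mathrm{lin}}[v]$ is divergence free, and \eqref{decouple} gives
\EQ{\label{approx}
 \Theta=\TT[a]+o(1),\qquad\tfrac12\Box(a^2)=\p^\al a\,\p_\al a-|a|^{2^*}+o(1),}
with errors measured in $L^1_x$. Third, Lemma~\ref{lem:local} and \eqref{layer} give $\de_0>0$ such that for large $T$
\EQ{\label{Str}
 \|u\|_{L^q(T<t<2T,\ s<\de_0t)}\lec1.}

\section{Solitons along a sequence of times}\label{s:seq}

We now rescale $a$ in place of $u$, setting $a_n(z)=T_n^\ka a(T_nz)$. From here on $\mu$ is the limit of $\p a_n\otimes\p a_n$. The limits $U$ and $\nu$ are unchanged, and \eqref{limcons} remains valid by \eqref{approx}.

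For every $T>0$ we have
\EQ{\label{weights}
 \iint_{\cC\cap\{T<t<2T\}}\frac{U^2}{s^2}\,dz\lec T,\qquad\int_{\cC\cap\{T<t<2T\}}\Big(\frac Ts\Big)^{1/2}d\nu\lec T.}
The first bound is Hardy's inequality on a ball. For the second, only the region $s<\de_0t$ matters. There $\nu=|U|^{2^*}dz$, by \eqref{Str} and $q>2^*$. Since $2^*=\frac13\cdot2+\frac23\cdot q$, on that region
\[
 \iint\Big(\frac Ts\Big)^{2/3}|U|^{2^*}\le\Big(\iint\frac{T^2U^2}{s^2}\Big)^{1/3}\Big(\iint|U|^q\Big)^{2/3}\lec T.
\]

\begin{lem}\label{lem:selfsim}
There is a sequence $T_n\to\I$ such that
\EQ{\label{selfsim}
 \int_1^2\!\!\int_{r<2t}\big[|\Gamma a_n|^2+a_n^2\big]dx\,dt\to0.}
\end{lem}
\begin{proof}
Start with any sequence and its limits. Put $\hat z=(t+1,x)$ and $\hat\rho=\sqrt{(t+1)^2-r^2}$, which is smooth and positive near $\cC$. Let $\bar\Theta$ be the tensor in brackets in \eqref{limcons}, and define
\[
 \cJ_\al=\hat\rho^{-1}\big[\bar\Theta_{\al\be}\hat z^\be+\ka U\p_\al U\big]+\tfrac\ka2\hat\rho^{-3}\hat z_\al U^2.
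\]
By \eqref{limcons}, the divergence of the bracket is $-(\frac12\mu^\ga_\ga-\frac1{2^*}\nu)$. Using $\p^\al\hat\rho^{-1}=\hat\rho^{-3}\hat z^\al$ and $\hat z^\al\hat z_\al=-\hat\rho^2$, we find
\[
 \p^\al\cJ_\al=\hat\rho^{-3}\mathcal M,\qquad\mathcal M:=\mu(\hat z,\hat z)+2\ka U\hat z^\al\p_\al U+\ka^2U^2.
\]
The measure $\mathcal M$ is the limit of $(\Gamma a_n+\dot a_n+\ka a_n)^2$, so it is positive. Hence $\int\cJ_0\,dx$ is nonincreasing in $t$.

The terms of $\cJ_0$ containing $\mu$ add up to a positive measure, because $r\le t+1$. On $\cC\cap\{T<t<2T\}$ with $T\ge1$ we have $\hat\rho^2\ge sT$. Therefore
\[
 \cJ_0\ge-C\Big[\Big(\frac Ts\Big)^{1/2}\nu+|\dot U|^2+\frac{U^2}{s^2}\Big]
\]
there. By \eqref{weights}, the averages of $\int\cJ_0\,dx$ over $[T,2T]$ are bounded below. It follows that $\int_{t\ge1}\hat\rho^{-3}d\mathcal M<\I$, and so $\mathcal M(\{T\le t\le2T\})=o(T^3)$ as $T\to\I$. The term $\dot a_n$ contributes only $O(T)$. Replacing $T_n$ by $TT_n$ and letting $T\to\I$ slowly, we get a new sequence with
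\[
 \int_1^2\!\!\int_{r<2t}|\Gamma a_n+\ka a_n|^2\,dx\,dt\to0.
\]

It remains to show that the limit $U$ of this sequence vanishes for $1<t<2$. It is homogeneous of degree $-\ka$ there. Let $\rho=\sqrt{t^2-r^2}$, and view $\rho^\ka U$ as a function on hyperbolic space. It solves
\[
 \Big(-\Delta_{\mathbb H^d}-\frac{d(d-2)}4\Big)(\rho^\ka U)=f(\rho^\ka U).
\]
The operator on the left is the conformal Laplacian. So in the ball model $y=x/(t+\rho)$, the function $Y(y)=(t+\rho)^\ka U$ solves $-\Delta Y=f(Y)$ in $B=\{|y|<1\}$.

For fixed $t\in(1,2)$ we have $1-|y|\simeq\rho\simeq\sqrt s$ and $dy\simeq\rho^{-1}dx$. Thus \eqref{weights} gives $Y\in L^{2^*}(B)$ and $Y/(1-|y|)\in L^2(B)$. Testing the equation with cut-offs of $Y$ shows that $Y\in H^1_0(B)$. The critical equation has no nonzero solution in $H^1_0(B)$, by Pohozaev's identity and unique continuation \cite[Theorem III.1.3]{S}. Hence $U=0$.
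\end{proof}

\begin{proof}[Proof of \eqref{seq}]
Take the sequence from Lemma~\ref{lem:selfsim}, and put
\[
 h_n(t)=\Big\|\dot a_n+\frac xt\cdot\na a_n\Big\|_{L^2(r<2t)}^2,\qquad k_n(t)=\|\na a_n\|_2^2-\|\dot a_n\|_2^2-\|a_n\|_{2^*}^{2^*}.
\]
Then $\int_1^2h_n\to0$. The functions $k_n$ are uniformly bounded, and $\int_1^{3/2}k_n\to0$ by \eqref{limcons}, \eqref{layer} and $U=0$. By the weak type maximal inequality there are $t_n\in[1,\frac32]$ with
\EQ{\label{good}
 h_n(t_n)+\sup_{0<\tau<1/2}\frac1\tau\int_{t_n}^{t_n+\tau}h_n\,dt\to0,\qquad\limsup_{n\to\I}k_n(t_n)\le0.}

Decompose $a_n(t_n)$ into profiles, and let $\fy^j\ne0$ be one of them. The $a_n$ are uniformly Lipschitz in time with values in $L^2$, so \eqref{selfsim} gives $a_n(t_n)\to0$ in $L^2(r<2t_n)$. Together with \eqref{layer}, this forces $\la_{j,n}\to0$ and, along a subsequence, $c_{j,n}/t_n\to\ell_j$ with $|\ell_j|<1$.

Rescale $a_n$ by $\la_{j,n}$ around $(t_n,c_{j,n})$. A subsequence converges locally uniformly in $t\ge0$, with values in $L^2_\loc$, to a function $V$ with $V(0)=\fy^j$. As $\|v(t)\|_{2^*}\to0$, $V$ is a weak solution of \eqref{NLW}. By \eqref{good}, $(\p_t+\ell_j\cdot\na)V=0$. Hence $\fy^j=Q^j_{\ell_j,1,0}$ for a static solution $Q^j$, and
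\EQ{\label{Nehari}
 \|\na\fy^j\|_2^2-\|\ell_j\cdot\na\fy^j\|_2^2=\|\fy^j\|_{2^*}^{2^*}.}
By Sobolev's inequality $\|\na\fy^j\|_2\gec1$. So there are only finitely many nonzero profiles, and the remainder $r_n$ tends to $0$ in $L^{2^*}$.

Let $b_n=(x/t_n)1_{r<t_n}$. By \eqref{good} and \eqref{layer}, $\dot a_n(t_n)=-b_n\cdot\na a_n(t_n)+o(1)$ in $L^2$. Orthogonality and \eqref{Nehari} now give
\[
 k_n(t_n)=\int\big[|\na r_n|^2-|b_n\cdot\na r_n|^2\big]dx+o(1).
\]
The integrand is at least $(1-|b_n|^2)|\na r_n|^2$. So by \eqref{good}, $\na r_n\to0$ in $L^2(r<(1-\de)t_n)$ for every $\de>0$. By \eqref{layer}, $r_n\to0$ in $\dot H^1$. The formula for $\dot a_n(t_n)$ identifies the second component. Scaling back gives \eqref{seq} at the times $T_nt_n$.
\end{proof}

\section{The variational structure in a moving frame}

Fix $|\ell|<1$ and $\ga=(1-|\ell|^2)^{-1/2}$. Constants may now depend on $\ell$. For $\fy\in\HH$ let
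\[
 d_\ell(\fy)=\dist_\HH(\fy,\cS_\ell),\qquad G(\fy)=E(\fy)-\ell\cdot P(\fy),\qquad D(\fy)=\tfrac1d\|\fy_1\|_{2^*}^{2^*}-G_\ell,
\]
where $G_\ell=J(W)/\ga$. On $\cS_\ell$ we have $G=G_\ell$ and $D=0$. Completing the square,
\EQ{\label{G}
 G(\fy)=\tfrac12\|\fy_2+\ell\cdot\na\fy_1\|_2^2+\tfrac12\big(\|\na\fy_1\|_2^2-\|\ell\cdot\na\fy_1\|_2^2\big)-\tfrac1{2^*}\|\fy_1\|_{2^*}^{2^*}.}

\begin{lem}\label{lem:var}
On bounded subsets of $\HH$,
\[
 d_\ell(\fy)+\|\fy_2+\ell\cdot\na\fy_1\|_2\lec|D(\fy)|+|G(\fy)-G_\ell|^{1/2}.
\]
\end{lem}
\begin{proof}
We may assume that the right side is small. Write $\fy_1(x)=\psi(A_\ell x)$ and $\|\psi\|_{2^*}=\theta\|W\|_{2^*}$, so that $|\theta-1|\lec|D(\fy)|$. Let $\mathfrak d=\|\na\psi\|_2^2-\theta^2\|\na W\|_2^2\ge0$ be the deficit in the sharp Sobolev inequality. Then
\[
 \ga G(\fy)-\tfrac\ga2\|\fy_2+\ell\cdot\na\fy_1\|_2^2=J(\psi)=J(W)+\tfrac12\mathfrak d+O((\theta-1)^2).
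\]
Hence $\mathfrak d+\|\fy_2+\ell\cdot\na\fy_1\|_2^2\lec|G(\fy)-G_\ell|+D(\fy)^2$. By the stability theorem of Bianchi and Egnell \cite{BE}, $\psi$ is within $O(\sqrt{\mathfrak d})$ in $\dot H^1$ of $\be W_{0,\la,c}$ for some $\be\in\R$, $\la$ and $c$. Comparing $L^{2^*}$ norms gives $|\be|=\theta+O(\sqrt{\mathfrak d})$.
\end{proof}

\section{The one-pass theorem}\label{s:onepass}

We prove a version which allows for radiation. Theorem~\ref{thm:onepass} follows by contradiction from the case $v_n=0$, in which Theorem~\ref{thm:bound} supplies the uniform bound.

\begin{prop}\label{prop:onepass}
Let $u_n$ be solutions on compact intervals $I_n$ and $v_n$ free waves, all uniformly bounded in $\HH$. Put $a_n=u_n-v_n$, and assume
\[
 \|v_n\|_{X(I_n)}+\sup_{I_n}\Big[\|v_n\|_{2^*}+\int|\p a_n||\p v_n|\,dx\Big]\to0.
\]
If $d_\ell(\vec a_n)\to0$ at both endpoints of $I_n$, then $\sup_{I_n}d_\ell(\vec a_n)\to0$.
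\end{prop}
\begin{proof}
Suppose that the supremum exceeds a small $\de>0$ along a subsequence. Fix $0<\eta\ll\de$ and drop the index $n$. Below, $o(1)$ refers to $n\to\I$ with $\eta$ fixed, and implicit constants are independent of $\eta$ and $n$. Relations \eqref{approx} hold uniformly on $I_n$. Since $\Theta$ is conserved,
\EQ{\label{EPa}
 E(\vec a(t))=\ga J(W)+o(1),\qquad P(\vec a(t))=\ga\ell J(W)+o(1).}

Choose a subinterval on which $d_\ell(\vec a)\ge\eta$, with equality at both ends, and which contains a time $t_*$ with $d_\ell(\vec a(t_*))=\de$. At the two ends, $\vec a$ is within $2\eta$ of solitons with parameters $(\la_1,c_1)$ and $(\la_2,c_2)$. The map $z\mapsto-z$ preserves $\ell$, so we may assume $\la_2\le\la_1$. By the symmetries, we may take the interval to be $[0,T]$ and the first soliton to be $\vec W_{\ell,1,0}$. By Lemma~\ref{lem:var} and \eqref{EPa}, for large $n$
\EQ{\label{Dlower}
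 |D(\vec a(t))|\gec\eta+\|\dot a+\ell\cdot\na a\|_2\qquad(0\le t\le T).}
In particular $D(\vec a(t))$ has a fixed sign.

\emph{Step 1: the cut-off.} We have $\|\vec W_{\ell,1,0}\|_{\HH(r>R)}^2\lec R^{-1}$. For $R$ at least a large constant $R_0$, Lemma~\ref{lem:local} gives
\EQ{\label{exta}
 \int_{r>t+R}\Big[|\p a|^2+|a|^{2^*}+\frac{a^2}{r^2}\Big]dx\lec\eta^2+R^{-1}+o(1)\qquad(0\le t\le T).}
At time $T$ a fixed amount of $\int|\na a|^2$ lies in the ball $B(c_2,1)$. Taking $R=R_0$, we deduce $|c_2|\le T+R_0+1$.

From now on $R=\eta^{-3/2}$, so that \eqref{exta} is $O(\eta^{3/2})$ for large $n$. With $\chi_0$ as in Section~\ref{s:blowup}, let
\[
 \chi(t,x)=\chi_0\Big(\frac{|x-c_2t/T|}{4(t+R)}\Big).
\]
Then $\chi=1$ for $r\le t+R$, and $r\lec t+R$ on the support of $\chi$. Moreover
\[
 (t+R)|\p\chi|\lec1+|c_2|/T,\qquad\int_0^T(1+|c_2|/T)\,dt\lec T+1.
\]

\emph{Step 2: the virial identity.} Define
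\[
 V(t)=\int\chi\Big[\sum_{j=1}^d(x_j-\ell_jt)(\Theta_{0j}+\ell_j\Theta_{00})+\frac{d-1}2a\dot a\Big]dx.
\]
Differentiate, using $\p^\al\Theta_{\al\be}=0$ and \eqref{approx}. Apart from $o(1)$ and the terms containing $1-\chi$ or $\p\chi$, the result is
\[
 \tfrac1d\|a\|_{2^*}^{2^*}-E(\vec a)+\ell\cdot P(\vec a)+\ell\cdot\big(P(\vec a)-\ell E(\vec a)\big).
\]
By \eqref{EPa} this equals $D(\vec a)+o(1)$. The cut-off terms are controlled by \eqref{exta}. Thus
\EQ{\label{virial}
 \Big|V(T)-V(0)-\int_0^TD(\vec a)\,dt\Big|\lec\eta^{3/2}(T+1).}

\emph{Step 3: the boundary terms.} Let $t\in\{0,T\}$, and let $(\la,c)$ be the parameters of the soliton at that time. Then $\la\le1$, and $\chi(t)$ is radial about $c$. Split $x-\ell t=(c-\ell t)+(x-c)$.

The first part contributes $(c-\ell t)\cdot\big(\ell E(\vec a)-P(\vec a)+O(\eta^{3/2})\big)$, which is $O(\eta^{3/2}(T+1))$ by \eqref{EPa}.

In the remaining terms, replace $\Theta$ by $\TT[a]$ at the cost $o(1)(T+R)$. If $\vec a$ were equal to the soliton $\vec w$, the integrand would be odd about $c$ and the integral would vanish. On the support of $\chi(t)$ we have
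\[
 \||x-c|\,\p w\|_2+\|w\|_2+\||x-c|f(w)\|_{2d/(d+2)}\lec\sqrt{T+R}.
\]
Since $\|\vec a-\vec w\|_\HH\le2\eta$, the inequalities of Hardy and Sobolev bound the difference by $C\eta\sqrt{T+R}+C\eta^2(T+R)$. Using $\eta\sqrt T\le\eta^{3/2}T+\eta^{1/2}$, we get for large $n$
\[
 |V(0)|+|V(T)|\lec\eta^{1/4}+\eta^{3/2}T.
\]

\emph{Step 4: conclusion.} By \eqref{virial} we have $\int_0^T|D(\vec a)|\,dt\lec\eta^{1/4}+\eta^{3/2}T$. By \eqref{Dlower} the last term can be absorbed, and then
\[
 \|a(t_*,\cdot+\ell t_*)-a(0)\|_2\le\int_0^T\|\dot a+\ell\cdot\na a\|_2\,dt\lec\eta^{1/4}.
\]
Now let $\eta\to0$, with $n$ large depending on $\eta$. The states $\vec a(t_*,\cdot+\ell t_*)$ form a bounded sequence $\fy^k$ with
\[
 d_\ell(\fy^k)=\de,\qquad G(\fy^k)\to G_\ell,\qquad r_k:=\fy^k_1-W_{\ell,1,0}\rightharpoonup0\ \text{ in }\dot H^1.
\]
By the Brezis--Lieb lemma, $\|r_k\|_{2^*}^{2^*}=d\,D(\fy^k)+o(1)\lec\de$. Therefore $\|r_k\|_{2^*}^{2^*}\lec\de^{2/d}\|\na r_k\|_2^2$. The same lemma and \eqref{G} give
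\[
 o(1)=G(\fy^k)-G_\ell\ge\tfrac12\|\fy_2^k+\ell\cdot\na\fy_1^k\|_2^2+\Big(\frac{1-|\ell|^2}2-C\de^{2/d}\Big)\|\na r_k\|_2^2+o(1).
\]
For small $\de$ this implies $\fy^k\to\vec W_{\ell,1,0}$ in $\HH$, contradicting $d_\ell(\fy^k)=\de$.
\end{proof}

\section{Scattering or one soliton}

We complete the proof of Theorem~\ref{thm:main}. Let $u$ be forward global and satisfy \eqref{range}. By \eqref{seq}, \eqref{approx} and \eqref{EP}, with $\ga_j=(1-|\ell_j|^2)^{-1/2}$,
\[
 \big(E(\vec u),P(\vec u)\big)=\big(\tfrac12\|\vec v\|_\HH^2,P(\vec v)\big)+\sum_{j=1}^NJ(Q^j)\,\ga_j(1,\ell_j).
\]
All these vectors lie in the closed forward light cone. The reverse triangle inequality gives
\[
 \sum_{j=1}^NJ(Q^j)\le\sqrt{E(\vec u)^2-|P(\vec u)|^2}<2J(W).
\]
By Section~\ref{ss:static}, either $N=0$, or $N=1$ and $Q^1$ is $\pm W$ up to the symmetries.

If $N=0$, then Lemma~\ref{lem:local} with $O=\R^d$ and $t_0=t_n$ gives $\vec a(t)\to0$ in $\HH$.

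If $N=1$, put $\ell=\ell_1$ and take $t_n$ increasing. By \eqref{decouple}, Proposition~\ref{prop:onepass} applies on the intervals $[t_n,t_{n+1}]$. Thus $d_\ell(\vec a(t))\to0$ as $t\to\I$. The two signs in $\cS_\ell$ are at positive distance from each other, so the sign is eventually constant. This proves \eqref{one}.

Finally, \eqref{layer} shows that $\vec a(t)\to0$ in $\HH(r>t)$. This forces $\la(t)=o(t)$ and $|c(t)|\le t+o(t)$. The localized center of energy $\Xi(t)=\int\chi_0(r/2t)\,x\,\Theta_{00}\,dx$ therefore satisfies
\[
 \Xi(t)=\ga J(W)c(t)+o(t),\qquad\Xi'(t)=P(\vec a(t))+o(1)=\ga J(W)\ell+o(1).
\]
Hence $c(t)=\ell t+o(t)$. \qed

\begin{thebibliography}{99}

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. \textbf{100} (1991).

\bibitem{BCLPZ} A. Bulut, M. Czubak, D. Li, N. Pavlovi\'c and X. Zhang, \emph{Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions}, Comm. Partial Differential Equations \textbf{38} (2013).

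\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. \textbf{42} (1989).

\bibitem{CHS5} X. Chen, J. Holmer and S. Shen, \emph{Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation}, arXiv:2611.17243.

\bibitem{CHS3c} X. Chen, J. Holmer and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.

\bibitem{CHS3} X. Chen, J. Holmer and S. Shen, \emph{Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences}, arXiv:2612.11685.

\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. \textbf{27} (2017).

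\bibitem{DKM13} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. \textbf{1} (2013).

\bibitem{DKM19} T. Duyckaerts, C. Kenig and F. Merle, \emph{Scattering profile for global solutions of the energy-critical wave equation}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{DKM23} T. Duyckaerts, C. Kenig and F. Merle, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. \textbf{230} (2023).

\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamics of threshold solutions for energy-critical wave equation}, Int. Math. Res. Pap. (2008).

\bibitem{G} P. G\'erard, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. \textbf{3} (1998).

\bibitem{GSV} J. Ginibre, A. Soffer and G. Velo, \emph{The global Cauchy problem for the critical nonlinear wave equation}, J. Funct. Anal. \textbf{110} (1992).

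\bibitem{H} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{J} J. Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}, Amer. J. Math. \textbf{141} (2019).

\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE \textbf{9} (2023).

\bibitem{JM} J. Jendrej and Y. Martel, \emph{Construction of multi-bubble solutions for the energy-critical wave equation in dimension 5}, J. Math. Pures Appl. \textbf{139} (2020).

\bibitem{JK} H. Jia and C. Kenig, \emph{Asymptotic decomposition for semilinear wave and equivariant wave map equations}, Amer. J. Math. \textbf{139} (2017).

\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation}, Acta Math. \textbf{201} (2008).

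\bibitem{KNS} J. Krieger, K. Nakanishi and W. Schlag, \emph{Global dynamics of the nonradial energy-critical wave equation above the ground state energy}, Discrete Contin. Dyn. Syst. \textbf{33} (2013), 2423--2450.

\bibitem{KNS2} J. Krieger, K. Nakanishi and W. Schlag, \emph{Center-stable manifold of the ground state in the energy space for the critical wave equation}, Math. Ann. \textbf{361} (2015).

\bibitem{L} H. Levine, \emph{Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$}, Trans. Amer. Math. Soc. \textbf{192} (1974).

\bibitem{S} M. Struwe, \emph{Variational Methods}, 4th ed., Springer, 2008.

\end{thebibliography}

\end{document}
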